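\documentclass[letterpaper]{scrartcl}

\usepackage{amssymb, amsthm, mathtools, cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\cp}{{\mathbb{C}_+}}
\newcommand{\ee}{{\mathbb{E}\,}}
\newcommand{\pp}{{\mathbb{P}}}
\newcommand{\oh}{{\mathcal{O}}}
\newcommand{\cn}{{\mathcal{N}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\hs}{{\mathrm{HS}}}
\newcommand{\sine}{{\mathrm{Sine}_1}}
\newcommand{\jb}[1]{{\langle #1\rangle}}
\newcommand{\beq}[1]{\begin{equation} \label{#1}}
\newcommand{\eeq}{\end{equation}}

\begin{document}
\title{\raggedright The Mobility Edge in the Ultrametric Ensemble}
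\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\minisec{Abstract}
We study the ultrametric ensemble, a hierarchical version of power-law random band matrices, throughout its spectrum and for every decay parameter $c>-1$. We prove that the local eigenvalue statistics are Poisson if and only if an explicit Thouless parameter tends to zero, and are those of the GOE if and only if it tends to infinity. For $c>0$ this extends a theorem of von Soosten and Warzel to all energies. For $-1<c<0$ it locates a sharp mobility edge, beyond which typical eigenfunctions concentrate on a single site.
\bigskip

\section{Introduction}
Power-law random band matrices \cite{MFDQS} are among the simplest random matrices expected to undergo an Anderson transition. Their hierarchical version is the ultrametric ensemble of Fyodorov, Ossipov and Rodriguez \cite{FOR}. Its transition has so far been studied as a function of the decay rate of the entries, with the energy held fixed. In this article the energy may move through the spectrum as the system grows, and we identify one quantity that decides between Poisson and random matrix statistics.

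Let $N=2^n$, and let $\mathcal P_r$ be the partition of $\{1,\dots,N\}$ into consecutive blocks of length $2^r$. The distance $d(x,y)$ is the least $r$ for which $x$ and $y$ share a block of $\mathcal P_r$, and $B_r(x)$ is the block containing $x$. Let $\Phi_{n,r}$ be the direct sum, over these blocks, of independent matrices from the Gaussian Orthogonal Ensemble (GOE) with entry variances $(1+\delta_{xy})2^{-r}$. With independent layers $\Phi_{n,r}$, the ensemble is
\[H_n=\sum_{r=0}^n\sqrt{t_r}\,\Phi_{n,r},\qquad t_r=2^{-(1+c)r}.\]
We assume $c>-1$ throughout. This is the range in which the normalizing constant of \cite{SW1} converges. We omit that constant, which loses nothing because our energies may depend on $n$.

Von Soosten and Warzel \cite{SW1,SW2} proved that for $c>0$ the eigenvalues near a fixed Lebesgue point of the density of states converge to a Poisson process, and that the eigenfunctions there are localized. For $-1<c<-1/2$, they proved complete delocalization and GOE statistics on fixed intervals where the density of states is bounded below \cite{SW3}. They left open both the existence of such intervals and the range $-1/2\le c<0$. In the Euclidean setting, Fan, Yang and Yin \cite{FYY} treat the delocalized bulk when the bandwidth grows as a power of $N$, and Fan and Zou \cite{FZ} prove bulk Poisson statistics for ordinary band matrices.

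To state our results, let $\nu_n$ be the density of the mean empirical eigenvalue measure of $H_n$, write $\jb E=1+|E|$, and set
\[\sigma^2=\frac{2}{1-2^{-2-c}},\qquad \varphi(E)=e^{-E^2/(2\sigma^2)},\qquad g_n(E)=N^{-c/2}\varphi(E).\]
We will see that $\nu_n$ is comparable to $\varphi$. Thus $g_n(E)$ compares the size $\sqrt{t_n/N}$ of the longest hopping terms with the level spacing $1/(N\varphi(E))$, in the spirit of the Thouless criterion \cite{ET}. We call a sequence $E_n$ \emph{admissible} if $N\varphi(E_n)/\jb{E_n}\to\infty$. This says only that the expected number of eigenvalues above $|E_n|$ diverges. The unfolded eigenvalue process at $E_n$ is
\[\xi_n(f)=\sum_{\lambda\in\sigma(H_n)}f\Big(N\int_{E_n}^\lambda\nu_n(E)\,dE\Big),\]
and $\sine$ denotes the bulk limit of the GOE with unit intensity.

\begin{theorem}[Local statistics]\label{thm:main}
Suppose $c>-1$ and let $E_n$ be admissible. Then:
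\begin{enumerate}
\item $\xi_n$ converges in distribution to the Poisson process of unit intensity if and only if $g_n(E_n)\to0$.
\item $\xi_n$ converges in distribution to $\sine$ if and only if $g_n(E_n)\to\infty$.
\end{enumerate}
\end{theorem}
The two sufficiency statements are proved in Sections \ref{sec:poisson} and \ref{sec:goe}, and necessity in Section \ref{sec:sharp}.

For $c>0$ the statistics are therefore Poisson along every admissible sequence. For $c=0$ they are Poisson exactly when $|E_n|\to\infty$, and they are never $\sine$. For $c<0$ both phases occur in the same matrix.

\begin{corollary}[Mobility edge]
Suppose $-1<c<0$, let $E_n$ be admissible, and put $E^*_n=\sigma\sqrt{|c|\log N}$. The limit of $\xi_n$ is Poisson if and only if $(|E_n|-E_n^*)\sqrt{\log N}\to+\infty$. It is $\sine$ if and only if the same quantity tends to $-\infty$.
\end{corollary}

Admissible energies extend to about $\sigma\sqrt{2\log N}$, and the expected number of eigenvalues beyond $E_n^*$ is of order $N^{1+c/2}/\sqrt{\log N}$. The same power of $N$ appears in a numerical count of anomalous edge states of power-law band matrices \cite{BHK}. Mobility edges have also been predicted for the related quantum sun model \cite{PSVZ} and established for a model of Rosenzweig--Porter type \cite{CEH}.

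Our second result shows that the eigenfunctions change at the same place. We say that a property holds for \emph{typical eigenfunctions near $E_n$} if the expected number of normalized eigenfunctions that violate it, among those with $|\lambda-E_n|\le1/\jb{E_n}$, is $o(N\varphi(E_n)/\jb{E_n})$. This is a vanishing fraction of the expected total.

\begin{theorem}[Eigenfunctions]\label{thm:vectors}
Suppose $c>-1$, let $E_n$ be admissible, and write $g_n=g_n(E_n)$.
\begin{enumerate}
\item If $g_n\to0$, there are radii $r_n$ with $n-r_n\to\infty$ such that, for every $\epsilon>0$, typical eigenfunctions near $E_n$ have mass at least $1-\epsilon$ in some ball $B_{r_n}(x)$. For $c>0$ any $r_n\to\infty$ will do, and for $c<0$ one may take $r_n=0$.
\item If $g_n\to\infty$, typical eigenfunctions near $E_n$ satisfy $\sum_x\psi(x)^4\le g_n^{-2}(\log g_n)^7$.
\end{enumerate}
\end{theorem}
Theorem \ref{thm:vectors} is proved in Section \ref{sec:vectors}. Both theorems rest on bounds for the density of states that are sharp up to a constant.

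\begin{theorem}[Density of states]\label{thm:dos}
For $c>-1$ there is $C<\infty$ such that $\nu_n(E)\le C\varphi(E)$ for all $E$, and $\nu_n(E)\ge\varphi(E)/C$ whenever $E^2\le N$. If $c>0$, then $\nu_n$ converges uniformly to a continuous function $\nu>0$.
\end{theorem}
The proof is in Section \ref{sec:dos}. In particular, the Poisson theorem of \cite{SW1} holds at every $E\in\rr$, with positive intensity $\nu(E)$, and every compact interval satisfies the bulk hypothesis of \cite{SW3}.

We follow \cite{SW1,SW2} in treating each layer as a Dyson Brownian motion, and \cite{SW3,SW4} in using its random characteristics. The Poisson limit is obtained by Minami's scheme \cite{Minami}, with the resampling argument of Combes, Germinet and Klein \cite{CGK}. The need for Wegner and Minami estimates proportional to the density of states near a spectral edge was recognized by Germinet and Klopp \cite{GK}. The final step towards $\sine$ is a theorem of Landon, Sosoe and Yau \cite{LSY}. The main additional ingredients are a weighted form of spectral averaging, a fluctuation bound without logarithmic loss, and a rigidity lemma for the hierarchical recursion.

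Some questions remain. We do not identify the limit of $\xi_n$ when $g_n$ has a finite positive limit, and we do not treat $c\le-1$. The exponent in the second part of Theorem \ref{thm:vectors} is not claimed to be optimal; \cite{SW3} gives a better one at fixed energy when $c<-1/2$. The first part is an $\ell^2$ statement, whereas \cite{SW1} bounds an $\ell^1$ correlator on mesoscopic windows.

\section{Proof of the Density of States Bounds}\label{sec:dos}
The letters $C$ and $\delta$ denote large and small positive constants that may change from line to line, and $\|\cdot\|_p$ is the norm of $L^p(\pp)$. We write $\varphi$ for $\varphi(E)$ when the energy is clear. This quantity changes by a bounded factor over distances $\oh(1/\jb E)$. Since $H_n$ and $-H_n$ have the same law, we may take $E\ge0$.

We work with the interpolation
\[H=H_n(t)=H_{n-1}\oplus H_{n-1}'+\Phi_t,\qquad 0\le t\le t_n,\]
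where $H'_{n-1}$ is an independent copy of $H_{n-1}$ and $\Phi_t$ is a symmetric matrix Brownian motion with variances $(1+\delta_{xy})t/N$. Thus $H_n(t_n)=H_n$. All bounds are uniform in $n\ge1$ and $t$. The entries of $H$ are independent up to symmetry. Those at distance $r\geq1$ have variance $s_r\le C2^{-r}t_r$, which decreases in $r$. The diagonal entries $V_x$ have a Gaussian density $\gamma\le\varphi$ with variance $\sigma_0^2$, where
\beq{eq:var}
\sigma_0^2=2+2s_1\le\sigma^2<4,\qquad \sigma^2-\sigma_0^2\le C/N,\qquad 2s_1\le2^{-2-c}\sigma^2.
\eeq

Let $G(z)=(H-z)^{-1}$ and $S_t(z)=N^{-1}\tr G(z)$. Let $\rho_x$ be the spectral measure at $x$, and let $\cn(J)$ count the eigenvalues in $J$. Denote by $H^{(x)}$ the minor without $x$ and by $h_x$ the off-diagonal part of row $x$, and put
\[\Sigma_x(E)=\langle h_x,(H^{(x)}-E)^{-1}h_x\rangle.\]
Then $G_{xx}(E)^{-1}=V_x-E-\Sigma_x(E)$. An eigenpair with $\psi_\lambda(x)\ne0$ satisfies $V_x=\lambda+\Sigma_x(\lambda)$ and $\psi_\lambda(x)^{-2}=1+\Sigma_x'(\lambda)$. A change of variables gives the spectral averaging identity
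\beq{eq:avg}
\int dV_x\sum_\lambda\psi_\lambda(x)^2F(\lambda,V_x)=\int dE\,F\big(E,E+\Sigma_x(E)\big),\qquad F\geq0.
\eeq
All sites are equivalent, so the mean density of states of $H$ is the continuous function
\beq{eq:dosformula}
\nu_{n,t}(E)=\ee\gamma\big(E+\Sigma_x(E)\big)\le1.
\eeq
To gain the factor $\varphi$, we average only over the sites that can support a large eigenvalue.

\begin{lemma}\label{lem:weights}
For $E\ge0$ there are random weights $\theta_x\ge0$ such that $\sum_x\theta_x\psi(x)^2\ge1$ for every normalized eigenfunction with eigenvalue at least $E$. The variables $w_x=\sup_{V_x}\theta_x\gamma(V_x)$ satisfy
\[\ee[w_x1_\Omega]\le C\varphi\,\big(\pp(\Omega)^\delta+\varphi^\delta\big),\qquad \Big\|\sum_xw_x\Big\|_p\le(C+C_p\varphi)N\varphi+C_p\]
for every event $\Omega$ and every $p\ge2$.
\end{lemma}
\begin{proof}
For bounded $E$ take $\theta_x=1$. For large $E$, let $q=\min\{n,\lceil E\rceil\}$ and $E_1=E-2/E$, and let $H_B$ be the restriction of $H$ to $B\in\mathcal P_q$. Let $R_r(x)$ be the matrix formed by the entries at distance exactly $r$ inside $B_r(x)$. The usual bound on the norm of a Gaussian matrix shows that $\|R_r(x)\|$ is subgaussian on the scale $\sqrt{t_r}$. Consequently $\ee\|H_B\|\le C\sqrt E$, and
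\[H\le\bigoplus_BH_B+\operatorname{diag}(\kappa_x),\qquad \kappa_x=\sum_{r>q}\|R_r(x)\|,\qquad\|\kappa_x\|_p\le C\sqrt p\,e^{-\delta E}.\]

Let $\mathcal B$ be the event that $\lambda_{\max}(H_B)>E_1$ and that $\lambda_{\max}(H_{B\setminus x})>E/2$ for all $x\in B$. For $x\in B$, let $h$ be the restriction of $h_x$ to $B$, and let $\theta_x$ be the sum of
\[\theta^{(1)}_x=E\Big(V_x+\frac{\|h\|^2}{E_1-E/2}-E_1\Big)_+,\quad\theta_x^{(2)}=E\,1_{\mathcal B}\lambda_{\max}(H_B),\quad\theta_x^{(3)}=(E\kappa_x-1)_+.\]
If $H_{B\setminus x}\le E/2$, completing the square gives $H_B\le E_1+E^{-1}\theta_x^{(1)}|\delta_x\rangle\langle\delta_x|$. If there is no such $x$, then either $H_B\le E_1$ or $\mathcal B$ occurs. In all cases $H\le E+E^{-1}\operatorname{diag}(\theta_x-1)$, which proves the first claim.

We next show that $\pp(\mathcal B)\le\varphi^{1+\delta}$. For a unit vector $\psi$, the variance of $\langle\psi,H_B\psi\rangle$ is at most $\sigma^2-2+2\max_x\psi(x)^2$. By the Borell--TIS inequality, there is probability at most $\varphi^{1+\delta}$ that $\|H_B\|>2E$ or that $\langle\psi,H_B\psi\rangle>E_1$ for some $\psi$ with $\max_x\psi(x)^2\le1-10^{-4}$. On the rest of $\mathcal B$, the top eigenvector is close to some $\pm\delta_x$, which forces $V_x\ge0.9E$. This is independent of the event $\lambda_{\max}(H_{B\setminus x})>E/2$. The rest of $\mathcal B$ therefore has probability at most $|B|\varphi^{0.81+0.25-o(1)}$, as required.

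Define $w_x^{(j)}$ from $\theta_x^{(j)}$. The inequality $\gamma(v)\le\varphi(E)e^{-E(v-E)/\sigma^2}$ gives
\[w_x^{(1)}\le C\varphi\exp\big((2+o(1))\|h\|^2/\sigma^2\big).\]
Since $2^{2+c}>2$, the last bound in \eqref{eq:var} implies $\|w_x^{(1)}\|_{1+\delta}\le C\varphi$. Also $w_x^{(1)}\le CE^2(1+\|h\|^2)$, so H\"older's inequality gives $\ee(w_x^{(1)})^p\le C_p\varphi^{1+\delta}$ for $p\ge2$.

The weight $\theta_x^{(2)}$ is nondecreasing in $V_x$, and $\gamma(v)\le\int_v^\infty|u|\gamma(u)\,du$. Hence $w_x^{(2)}$ is at most the average of $|V_x|\theta_x^{(2)}$ over $V_x$, and $\ee(w_x^{(2)})^p\le C_p\varphi^{1+\delta}$ for $p\ge1$. The subgaussian bound on $\kappa_x$ gives $\|w_x^{(3)}\|_p\le C_p\varphi^2$. The first estimate of the lemma follows.

Finally, the sums $\sum_{x\in B}(w_x^{(1)}+w_x^{(2)})$ over different blocks are independent. Their means are at most $C|B|\varphi$, and their $p$-th moments are at most $C_p|B|^p\varphi^{1+\delta}\le C_p\varphi$. Rosenthal's inequality gives the second estimate.
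\end{proof}

\begin{theorem}\label{thm:wegner}
Let $E\ge0$, let $J\subset[E,\infty)$ be an interval of length at most $2$, and put $\ell=N\varphi(E)|J|$. Then, for $p\geq2$,
\beq{eq:wegner}
\ee\cn(J)\le C\ell,\qquad\|\cn(J)\|_p\le\min\{CN|J|,\,(C+C_p\varphi)\ell\}+C_p.
\eeq
If $N\varphi\ge1$ and $\ell\le1$, then also
\beq{eq:minami}
\ee\cn(J)(\cn(J)-1)\le C\ell^{3/2}.
\eeq
\end{theorem}
\begin{proof}
Write $\cn=\cn(J)\le\sum_x\theta_x\rho_x(J)$. Resampling $V_x$ changes $\cn$ by at most one and leaves $w_x$ unchanged. Integrating over the original $V_x$ with \eqref{eq:avg}, we obtain
\[\ee[\cn\phi(\cn)]\le|J|\,\ee[\mathcal W\phi(\cn+1)],\qquad\mathcal W=\sum_xw_x,\]
for every nondecreasing $\phi\ge0$. The choice $\phi=1$ bounds the mean. The choice $\phi(k)=k^{p-1}$ gives
\[\|\cn\|_p^p\le|J|\|\mathcal W\|_p(\|\cn\|_p+1)^{p-1},\]
so $\|\cn\|_p\le\max\{p,e|J|\|\mathcal W\|_p\}$. Applying this with the weights of Lemma \ref{lem:weights}, and with $\theta_x=1$, proves \eqref{eq:wegner}. Under the additional hypotheses, the case $p=2$ gives $\|\cn\|_2^2\le C\ell$. The choice $\phi(k)=(k-1)_+$ then bounds the left side of \eqref{eq:minami} by $|J|\|\mathcal W\|_2\|\cn\|_2\le C\ell^{3/2}$.
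\end{proof}

Summing \eqref{eq:wegner} over dyadic intervals around $E$, and using that $\jb E\varphi((E-1)_+)$ is bounded, we obtain
\beq{eq:ims}
\|\im S_t(E+iy)\|_p\le C_p(\varphi+y),\qquad y\ge1/(N\varphi).
\eeq
The lower bound on the density of states comes from the next lemma.

\begin{lemma}\label{lem:tight}
The variables $\jb E\,\Sigma_x(E)$ are tight, uniformly in $n$, $t$ and $E$.
\end{lemma}
\begin{proof}
Let $\Sigma^{[r]}$ be defined like $\Sigma_x(E)$, with $h_x$ restricted to $B_r(x)$. Let $\Gamma$ be the compression of $(H^{(x)}-E)^{-1}$ to $B_r(x)\setminus x$. By the Schur complement formula, $\Gamma^{-1}$ is the sum of $\operatorname{diag}(V_y)$ and an independent matrix, so its mean spectral measures have densities at most one. For $u\ge1$, the event $\Omega=\{\|\Gamma\|\le2^ru\}$ thus satisfies
\[\pp(\Omega^c)\le C/u,\qquad\ee1_\Omega|\Gamma_{yy}|\le C\log(2^ru),\qquad\ee1_\Omega(\Gamma^2)_{yy}\le C2^ru.\]
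Given $\Gamma$, the difference $D_r=\Sigma^{[r]}-\Sigma^{[r-1]}$ has mean $s_r\sum_{d(x,y)=r}\Gamma_{yy}$ and variance at most $4s_r\sum_ys_{d(x,y)}(\Gamma^2)_{yy}$. Hence $\ee1_\Omega|D_r|\le C\sqrt{t_ru}$. Optimizing in $u$ gives $\pp(|D_r|>v)\le C(\sqrt{t_r}/v)^{2/3}$. Summing with geometrically decreasing thresholds,
\beq{eq:tail}
\pp\big(|\Sigma_x(E)-\Sigma^{[q]}|>v\big)\le C(\sqrt{t_q}/v)^{2/3}.
\eeq
The case $q=0$ shows that $\Sigma_x(E)$ is tight.

It remains to consider $E\to\infty$. Take $q=\min\{n,\lceil E\rceil\}$. By \eqref{eq:tail}, it suffices to prove that $E\Sigma^{[q]}$ is tight. Let $G_2$ be the compression of $G(E)$ to two sites $y,z$, and put $v_*=E+\Sigma_y(E)$. The mean spectral density of $G_2^{-1}$ at the site $y$ and the point $\tau$ is
\[\ee\Big[\gamma(v_*+\tau)\frac{\gamma(V_z+\tau)}{\gamma(V_z)}\Big]\le\nu_{n,t}(E)^{1/2}e^{\tau^2/\sigma_0^2}\le Ce^{-E^2/16+\tau^2/2}.\]
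The formula follows from spectral averaging in $V_y$ and a shift of $V_z$. The bound uses the Cauchy--Schwarz inequality and $\gamma(v+\tau)^2\le\gamma(v)e^{\tau^2/\sigma_0^2}$. Integrating over $|\tau|\le E/8$, we see that $\pp(\|G_2\|>8/E)\le Ce^{-E^2/32}$.

With probability tending to one, we therefore have $|G_{yz}|\le8/E$ for all $y,z\in B_q(x)$. Since $\Sigma_x(E)$ is tight, we also have $|G_{xx}|^{-1}\le2E$. The entries $G_{yz}-G_{yx}G_{xz}/G_{xx}$ of $(H^{(x)}-E)^{-1}$ on this block are then at most $136/E$. This last event is independent of $h_x$, and on it the average of $|\Sigma^{[q]}|^2$ over $h_x$ is at most $C/E^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dos}]
The upper bound is contained in \eqref{eq:wegner}. The lower bound follows from \eqref{eq:var}, \eqref{eq:dosformula} and Lemma \ref{lem:tight}. Both hold for every $\nu_{n,t}$.

Split $\Phi_{n,0}$ into two independent diagonal matrices with entries of variance one. Use the first for spectral averaging, and separate from the second its scalar part. This exhibits $\nu_n$ as the convolution of a bounded density with a Gaussian of variance $1/N$, so $|\nu_n'|\le C\sqrt N$. By Weyl's inequality, the distribution functions of $\nu_n$ and $\nu_{n-1}$ differ by at most $C\ee\|\Phi_{t_n}\|\le C\sqrt{t_n}$. Interpolation gives $\sup|\nu_n-\nu_{n-1}|\le C(Nt_n)^{1/4}$, which is summable for $c>0$.
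\end{proof}

\section{Proof of Local Stability}\label{sec:stability}
Each layer translates the spectrum by an amount that may greatly exceed the level spacing. We therefore compare consecutive layers in a moving frame. The speed of this frame is $-\re\ee S_t$, so we must control the fluctuations of $S_t$. Put
\[\eta_n(E)=\max\{1/(N\varphi(E)),\,t_n\varphi(E)\}.\]

\begin{theorem}\label{thm:fluct}
For $p\ge2$ there are $C_p,\delta_p>0$ such that, for $z=E+iy$ with $y\ge\eta_n(E)$,
\[\|S_t(z)-\ee S_t(z)\|_p\le C_p\varphi\big((\eta_n/y)^{\delta_p}+N^{-\delta_p}\big)+C_p\jb E^2N^{-1/2}.\]
\end{theorem}

The proof is a bootstrap. Fix $n_1$, and let $\Lambda\ge1$ be the least number such that
\[\|S_t(z)-\ee S_t(z)\|_2\le\Lambda\big(\varphi+\jb E^2N^{-1/2}\big)\]
for all $n\le n_1$, $t\le t_n$, $E\in\rr$ and $y\ge\eta_n(E)$. It is finite because $|S_t(z)|\le N$ in this range. By a \emph{test function} we mean a smooth real $f$ supported in $[-1,1]$ with $\|f\|_{C^2}\le1$.

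\begin{lemma}\label{lem:step}
Let $n\le n_1$ be large, let $t\le t_n$ and $2\eta_n(E)\le y\le1/\jb E$, and put $\ell=N\varphi y$. There is a deterministic $E'$ with $|E'-E|\le Cnt_n$ such that, for every test function $f$, the matrices $F_t=f((H_n(t)-E)/y)$ and $F_0=f((H_n(0)-E')/y)$ satisfy
\[\ee|\tr F_t-\tr F_0|+\ee\|F_t-F_0\|_\hs^2\le C\ell\Big(t_n+\Lambda\sqrt{t_n\varphi/y}\Big).\]
\end{lemma}
\begin{proof}
Solve $\dot E(s)=-b_s$ with $E(t)=E$, where $b_s=\re\ee S_s(E(s)+iy)$, and put $E'=E(0)$. The Wegner bound gives $|b_s|\le C\log(2/y)\le Cn$. Since $N\varphi\ge1$, we have $E^2\le Cn$. Hence $\varphi(E(s))=(1+o(1))\varphi$ and $y\geq\eta_n(E(s))$.

Let $x_j$ be the eigenvalues of $(H_n(s)-E(s))/y$, and let $F_s$ be $f$ of this matrix. By It\^o's formula, the drift of $F_s$ is diagonal in the eigenbasis, with entries
\[\frac1{Ny^2}\Big(\sum_jf[x_i,x_i,x_j]+\frac12f''(x_i)+Nyb_sf'(x_i)\Big),\]
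where $f[x,x,u]=(f(u)-f(x)-f'(x)(u-x))/(u-x)^2$. Considering separately $|x|\le2$ and $|x|>2$ gives
\[\Big|f[x,x,u]+f'(x)\re\frac1{u-i}\Big|\le C\Big(\frac{1_{|x|\le2}}{1+u^2}+\frac{1_{|u|\le2}}{1+x^2}\Big).\]
The trace norm of the drift is thus at most
\[C\,\#\{j:|x_j|\le2\}\Big(\frac{|S_s(E(s)+iy)-b_s|}y+\frac1{Ny^2}\Big).\]
By \eqref{eq:wegner}, \eqref{eq:ims} and the definition of $\Lambda$, its expected time integral is at most
\[C\ell\,\frac{t_n}y\big(y+\Lambda\varphi+\Lambda nN^{-1/2}\big)\le C\ell\Big(t_n+\Lambda\sqrt{t_n\varphi/y}\Big).\]
Here we used $1/(Ny)\le\varphi$, $t_n\varphi\le y$ and $n\sqrt{t_n}\le C$. The martingale part of $\tr F_s$ has variance at most $C\ell t_n/(Ny^2)\le C\ell^2t_n\varphi/y$. This proves the bound on the trace. For the other bound, write
\[\|F_t-F_0\|_\hs^2=\tr F_t^2-\tr F_0^2-2\tr F_0(F_t-F_0),\]
take expectations, and apply the drift estimate to $f^2$ and $f$.
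\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fluct}]
A dyadic partition of unity writes $(\lambda-z)^{-1}$ as a remainder with Lipschitz constant $C\jb E^2$ plus terms $Ca^{-1}f_a((\lambda-E)/a)$. Here $a=2^jy\le1/(2\jb E)$, and the real and imaginary parts of $f_a$ are test functions. There are at most $Cn$ such terms. By Gaussian concentration, the remainder contributes at most $C_p\jb E^2N^{-1/2}$.

Fix $a$, and put $X=\tr f_a((H-E)/a)$, $\ell=N\varphi a$ and $\vartheta=\Lambda^2\eta_n/a+1/N$. We have $\|X\|_p\le C_p\ell$ by \eqref{eq:wegner}. Suppose $\vartheta$ is small, and let $k=\lfloor\delta\log_2(1/\vartheta)\rfloor$ with $\delta$ small. Then $k\le n/2$ and $\eta_{n-j}\le2^{(2+c)j}\eta_n\le a/4$ for $j\le k$. We may therefore apply Lemma \ref{lem:step} to each block at the levels $n,\dots,n-k+1$.

This replaces $X$ by a sum of $2^k$ independent variables, at a cost in $L^1$ of at most $C\ell\,2^{Ck}\vartheta^{\min\{1/2,\,1+c\}}$. Each variable has $L^2$ norm at most $C\ell2^{-k}$, so the sum has standard deviation at most $C\ell2^{-k/2}$. Thus $\|X-\ee X\|_1\le C\ell\vartheta^\delta$ with a new $\delta$. Interpolating with the $L^{2p}$ bound and summing over $a$ gives
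\beq{eq:boot}
\|S_t(z)-\ee S_t(z)\|_p\le C_p\varphi\sum_a\min\{1,\Lambda^2\eta_n/a+1/N\}^{\delta_p}+C_p\jb E^2N^{-1/2}.
\eeq
The sum is at most $C_p\log(2\Lambda)$. Taking $p=2$, we find $\Lambda\le C\log(2\Lambda)$, so $\Lambda$ is bounded independently of $n_1$. Inserting this into \eqref{eq:boot} proves the theorem.
\end{proof}

From now on, Lemma \ref{lem:step} is available for all large $n$ with $\Lambda=C$.

\section{Proof of Poisson Statistics}\label{sec:poisson}
For the rest of the paper, $E_n\geq0$ is admissible, $\varphi=\varphi(E_n)$ and $g_n=g_n(E_n)$, so that $g_n^2=Nt_n\varphi^2$. All arguments apply equally along subsequences. It is convenient to use the linear rescaling
\[\mu_n(f)=\sum_{\lambda\in\sigma(H_n)}f\big(N\varphi\,(\lambda-E_n)\big).\]
Then $\xi_n$ is the image of $\mu_n$ under a primitive $u_n$ of the intensity of $\mu_n$. By Theorem \ref{thm:dos}, $1/C\le u_n'\le C$ on each compact set for large $n$. Passing to a subsequence, we may assume that $\mu_n$ converges in distribution and that $u_n$ converges locally uniformly to a bi-Lipschitz map $u$. By the moment bounds \eqref{eq:wegner}, the limit of $\mu_n$ has intensity $du$.

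Suppose $g_n\to0$. Fix a smooth compactly supported $f\ge0$ and a large integer $k$. Choose $R\ge2^{k+3}$ with $\operatorname{supp}f\subset[-R,R]$. The scale $y=R/(N\varphi)$ satisfies the hypotheses of Lemma \ref{lem:step} at the levels $n,\dots,n-k+1$, and $t_{n-j}\varphi/y\to0$ for fixed $j$. Hence there is a sum $\mu_n'$ of $2^k$ independent, identically distributed point processes such that
\[\ee|\mu_n(f)-\mu_n'(f)|+\ee|\mu_n(1-e^{-f})-\mu_n'(1-e^{-f})|\to0.\]
Each summand $\mu''_n$ is the rescaled spectrum of a copy of $H_{n-k}$ near a deterministic energy $E_n+o(1/\jb{E_n})$. By \eqref{eq:wegner} and \eqref{eq:minami},
\[1-\ee e^{-\mu_n''(f)}=\ee\mu_n''(1-e^{-f})+\oh(2^{-3k/2})=\oh(2^{-k}),\]
with constants depending only on $f$ and $c$. It follows that
\[\limsup_{n\to\infty}\big|\log\ee e^{-\mu_n(f)}+\ee\mu_n(1-e^{-f})\big|\le C2^{-k/2}.\]
Since $k$ is arbitrary, the limit of $\mu_n$ is Poisson with intensity $du$. Therefore $\xi_n$ converges to the Poisson process of unit intensity.

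\section{Proof of GOE Statistics}\label{sec:goe}
We first pass to microscopic units. Given real $E'$ and $b$ with $E'-t_n\varphi b=E_n$, set $s=N\varphi^2t$, $T=g_n^2$ and
\beq{eq:micro}
M_s=N\varphi\,(H_n(t)-E')+bs=M_0+bs+W_s,\qquad m_s(z)=\tr(M_s-z)^{-1}-b.
\eeq
Here $W_s$ is a symmetric matrix Brownian motion with variances $(1+\delta_{xy})s$, and $\mu_n$ is the spectrum of $M_T$. For $Y\ge2\max\{1,T\}$, the intermediate value theorem lets us choose $E'=E_n+\oh(nt_n)$ and $b$ so that $\re\ee m_0(iY)=0$. We call this the frame \emph{centered at height $Y$}. If $g_n$ is bounded below, then $c\leq0$ and $N\varphi^2\ge N^{1+c}/C$, so the last term in Theorem \ref{thm:fluct} is $o(\varphi)$. If also $Y=\oh(1+T)$, that theorem and \eqref{eq:ims} give
\beq{eq:center}
\limsup_{n\to\infty}\|m_0(iY)\|_p\le C_p.
\eeq

For any dimension and any initial matrix, It\^o's formula gives
\beq{eq:burgers}
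dm_s=\big(m_sm_s'+\tfrac12m_s''\big)ds+d\mathcal M_s,\qquad d\langle\mathcal M,\overline{\mathcal M}\rangle_s=2\tr|M_s-z|^{-4}\,ds.
\eeq
As in \cite{SW4}, a \emph{characteristic} is a solution of $\dot z_s=-m_s(z_s)$.

\begin{lemma}\label{lem:char}
The following hold for every $M_0$, $b$ and dimension, with an absolute constant $C$.
\begin{enumerate}
\item Let $z_0=w$ with $\im w\geq1$, and let $u\ge C$. Outside an event of probability $C\log(2\im w)e^{-u^2/C}$, we have $|m_s(z_s)-m_0(w)|\le u/\im z_s$ as long as $\im z_s\ge1$.
\item Suppose $y\ge C$, $\tau\le y$, $\im m_0(iy)\le1/(100y)$ and $\tau|m_0(iy)|\le y/2$. Outside an event of probability $Ce^{-y/C}$, all $|z|\le y$ satisfy
\[\|(M_\tau-z)^{-1}\|_\hs\le1/y,\qquad|m_\tau(z)-\re m_0(iy)|\le1/y.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $y_s=\im z_s$. The drift of $m_s(z_s)$ is at most $\im m_s/y_s^2$, and the rate of its quadratic variation is at most $2\im m_s/y_s^3$. Since $\dot y_s=-\im m_s$, their integrals up to time $s$ are at most $1/y_s$ and $1/y_s^2$. The exponential martingale inequality at dyadic heights proves the first part.

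For the second, start at $iy$ and stop when $|m_s(z_s)-m_0(iy)|=1/(100y)$. Until then $\im m_s\le1/(50y)$ and $y_s\ge y-1/50$. The total drift is at most $C/y^2$ and the quadratic variation at most $C/y^3$, so stopping before time $\tau$ has probability at most $Ce^{-y/C}$. Otherwise the eigenvalues of $M_\tau$ obey $\sum_j|x_j-z_\tau|^{-2}\le1/(49y^2)$. For $|z|\le y$ we have $|z-z_\tau|\le3y$, hence $|x_j-z|\ge\frac47|x_j-z_\tau|$. Both bounds follow.
\end{proof}

We now assume $g_n\to\infty$. The key step is to show that the initial spectrum is flat on the scale $T$. It relies on a deterministic fact.

\begin{lemma}\label{lem:rigid}
Let $0<\varrho<1$. Let $F_v$ be holomorphic functions on $\cp$, indexed by finite binary words, with $0\le\im F_v\le L$. Suppose that, for real constants $\beta_v$,
\beq{eq:rec}
F_v(z)=\beta_v+\tfrac12(F_{v0}+F_{v1})\big(\varrho(z+F_v(z))\big).
\eeq
Then every $F_v$ is constant.
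\end{lemma}
\begin{proof}
It suffices to treat the root. Put $z_\emptyset=z$ and $z_{v0}=z_{v1}=\varrho(z_v+F_v(z_v))$. Define
\[y_v=\im z_v,\qquad a_v=\im F_v(z_v),\qquad\Pi_v=|dz_v/dz|\,y_\emptyset/y_v.\]
The heights $y_v$ are bounded by $y_\emptyset+L/(1-\varrho)$. The Schwarz--Pick inequality for $e^{\pi F_v/L}$ gives
\[y_v|F_v'(z_v)|\le\frac L\pi\sin\frac{\pi a_v}L\le a_v.\]
Consequently, with $\delta>0$ independent of $v$,
\[\Pi_{v0}=\Pi_{v1}=\Pi_v\frac{y_v|1+F_v'(z_v)|}{y_v+a_v}\le\Pi_v(1-\delta a_v^3).\]
Let $[\,\cdot\,]_k$ denote the average over words of length $k$. Iterating \eqref{eq:rec} and differentiating shows that $D=y_\emptyset|F_\emptyset'(z)|\le[\Pi a]_k$. Since $\Pi_v\le1$, Jensen's inequality yields
\[[\Pi]_k-[\Pi]_{k+1}\ge\delta[\Pi a^3]_k\ge\delta[\Pi a]_k^3\ge\delta D^3\]
for every $k$. The left side is summable, so $D=0$.
\end{proof}

\begin{theorem}\label{thm:flat}
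Suppose $g_n\to\infty$, and center the frame at height $2T$. Every subsequence has a further subsequence along which $m_0(Tw)\to i\kappa$ in probability, locally uniformly in $w\in\cp$, for a deterministic $\kappa>0$.
\end{theorem}
\begin{proof}
Label the blocks of $\mathcal P_{n-k}$ by words $v$ of length $k$. For each block, form \eqref{eq:micro} at level $n-k$, keeping the number $\varphi=\varphi(E_n)$. The duration is $T_k=2^{n-k}t_{n-k}\varphi^2\to\infty$. Center the frame at height $2T_k$, and let its final energy be the initial energy of the frame one level above. Put
\[\widetilde F_v(w)=m_0^v(T_kw),\qquad F_v(z)=m^v_{T_k}(T_kz).\]
With $\varrho=2^{-(1+c)}$ and deterministic real $\beta_k$, we have
\beq{eq:super}
\widetilde F_v(w)=\beta_k+\tfrac12(F_{v0}+F_{v1})(\varrho w).
\eeq
By \eqref{eq:center}, $\limsup_n\|\widetilde F_v(2i)\|_p\le C_p$, with $C_p$ independent of $v$. Thus $\widetilde F_v$ is tight for locally uniform convergence.

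Fix $w$ and $\epsilon>0$, and apply the first part of Lemma \ref{lem:char} at $T_kw$ with $u=\log T_k$. On the event $\im(w-\widetilde F_v(w))\ge\epsilon$, with probability $1-o(1)$ the characteristic ends at $T_k(w-\widetilde F_v(w)+o(1))$, and the value of $m^v$ there is $\widetilde F_v(w)+o(1)$. Taking $\im w$ large shows that $F_v$ is tight, and then \eqref{eq:super} shows that $\beta_k$ is bounded in $n$. Pass to a subsequence along which $\varphi$ and all $\beta_k$ converge and all these functions converge jointly in distribution. We keep the notation for the limits. They satisfy \eqref{eq:super}, and $F_v(w-\widetilde F_v(w))=\widetilde F_v(w)$ whenever $\im w>\im\widetilde F_v(w)$.

By \eqref{eq:wegner}, the representing measure of $\widetilde F_v$ gives an interval $J$ a mass whose $L^p$ norm is at most $L|J|/\pi$, with $L$ independent of $p$ and $v$. Indeed, we use the second term in the minimum if $\varphi\to0$, and the first otherwise. The measure therefore has density at most $L/\pi$ almost surely. There is no linear term, since \eqref{eq:ims} bounds $\ee\im\widetilde F_v(iy)$ uniformly in $y$. Hence $0\le\im\widetilde F_v\le L$.

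The identity $F_v(z)=\widetilde F_v(z+F_v(z))$ now holds on the open image of $\{\im w>L\}$ under $w\mapsto w-\widetilde F_v(w)$, and so on all of $\cp$. Together with \eqref{eq:super}, this gives the hypotheses of Lemma \ref{lem:rigid}. Thus each $F_v=\widetilde F_v$ is a random constant. For every $k$, the constant at the root is a deterministic number plus the average of $2^k$ independent variables with bounded variances. It is therefore deterministic. Its real part vanishes by the choice of frame, and its imaginary part is positive by the lower bound on $\nu_{n,0}$.
\end{proof}

We continue along such a subsequence and condition on initial data for which $m_0=i\kappa+o(1)$ on the disc $\mathcal D=\{|w-i\kappa T|\le\kappa T/2\}$. Put $K=\sqrt T$. Let $s\in[T-K,T]$, and let $z$ satisfy $|z|\le4K$ and $\im z\ge\log^3T$. The map $w\mapsto z+sm_0(w)$ sends $\mathcal D$ into itself, so it has a fixed point $w$. Apply Lemma \ref{lem:char} to the characteristic from $w$, with $u=\log T$. As long as its height exceeds $\frac12\log^3T$, it descends at speed $\kappa+o(1)$, and its velocity differs from $-m_0(w)$ by at most $u$ divided by the height. It therefore stays within $C\log^2T$ of the line $w-s'm_0(w)$. With probability at least $1-T^{-10}$, we get
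\beq{eq:hit}
z_s=z+\oh(\log^2T),\qquad m_{s'}(z_{s'})=i\kappa+o(1)\quad\text{for all }s'\le s.
\eeq

Set $\tau=K^{0.02}$. A union bound over a unit grid and the Schwarz--Pick inequality show that, with probability $1-o(1)$,
\beq{eq:locallaw}
m_{T-\tau}(z)=i\kappa+o(1)\quad\text{uniformly for }|z|\le3K,\ \im z\ge K^{0.01}.
\eeq
We will use the following result, stated in the form that we need.

\begin{proposition}[{\cite[Thm.~2.2]{LSY}}]\label{prop:lsy}
Let $V$ be a deterministic diagonal matrix of size $D$ with $\|V\|\le D^C$. Suppose that the imaginary part of its normalized Stieltjes transform lies in $[1/C,C]$ on $[-G_*,G_*]+i[\eta_*,10]$, where $D^{\delta-1}\le\eta_*\le D^{-\delta}$ and $G_*\le D^{-\delta}$. Let $\eta_*D^\delta\le t\le D^{-\delta}G_*^2$ and $|E|\le G_*/2$, and let $\Phi$ be a GOE matrix with variances $(1+\delta_{ij})/D$. Then the correlation functions of $V+\sqrt t\,\Phi$ at $E$, rescaled by the density of the free convolution of $V$ with the semicircle law of variance $t$, converge vaguely to those of $\sine$ as $D\to\infty$.
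\end{proposition}

This cannot be applied to $H_n$ directly, since $K$ may grow arbitrarily slowly and the local density may be far below the density in the center of the spectrum. We first remove the distant eigenvalues.

\begin{proof}[Proof of convergence to $\sine$]
Condition on $A=M_{T-\tau}$ satisfying \eqref{eq:locallaw}, and diagonalize it. Then $M_T=A+b\tau+W$, where $W$ is distributed as $W_\tau$. Split the eigenvalues $a_j$ of $A$ into $I=\{j:|a_j|\le K\}$ and its complement $O$. Put $m^I(z)=\tr(A_I-z)^{-1}$ and $m^O=m_{T-\tau}-m^I$. By \eqref{eq:locallaw}, $\sum_Oa_j^{-2}\le C/K$. For $|z|\le K/2$ and $\im z\ge K^{0.01}$, it follows that
\beq{eq:inner}
\im m^O(z)\le C\,\frac{\im z}K,\quad\im m^I(z)=\kappa+o(1)+\oh\Big(\frac{\im z}K\Big),\quad\tr|A_I-z|^{-1}\le C\log K.
\eeq
In particular, $D=|I|$ is comparable to $K$. Put $a=\re m^O(iK^{1/3})=\oh(\log K)$.

Proposition \ref{prop:lsy} applies to $V=A_I/D$ with $\eta_*=K^{0.01}/D$, $G_*=K^{-1/4}$, $t=\tau/D$ and $E=\tau a/D$. The free convolution is computed from the unique fixed point of $w\mapsto z+\tau m^I(w)$, see \cite{Biane}. For $z$ near $\tau a$, \eqref{eq:inner} shows that this map preserves the rectangle $|\re w|\le\sqrt K$, $\kappa\tau/2\le\im w\le2\kappa\tau$. The density of the free convolution at $E$ is thus $\kappa/\pi+o(1)$. Since $\sine$ is determined by its correlation functions, the spectrum of $A_I+W_{II}-\tau a$ converges in distribution to $\sine$ rescaled to intensity $\kappa/\pi$.

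It remains to compare this matrix with $M_T$. Fix $z\in\cp$ and set
\[R=(A_I+W_{II}-\tau a-z)^{-1},\qquad G_O=(A_O+b\tau+W_{OO}-z)^{-1}.\]
The second part of Lemma \ref{lem:char}, applied to $A_O$ with $y=K^{1/3}$, gives with probability $1-o(1)$
\[\|G_O\|_\hs\le K^{-1/3},\qquad|\tr G_O-b-a|\le K^{-1/3}.\]
Next let $y_1=K^{0.03}$ and $P=|A_I-iy_1|^{-1/2}$. Chevet's inequality for Gaussian matrices gives
\[\ee\|PW_{II}P\|\le C\sqrt\tau\,\|P\|\,\|P\|_\hs\le C\sqrt{\tau\log K/y_1}\to0.\]
A Neumann series then yields $\tr|A_I+W_{II}-iy_1|^{-1}\le C\log K$. Hence $\tr|R|\le C_zy_1\log K\le K^{0.04}$ with probability $1-o(1)$.

Condition on $W_{II}$ and $W_{OO}$ satisfying these bounds. By the Schur complement formula, the $II$ block of $(M_T-z)^{-1}$ is $R^{1/2}(1-X)^{-1}R^{1/2}$, where
\[X=R^{1/2}\big(W_{IO}G_OW_{OI}-\tau(b+a)\big)R^{1/2}.\]
In the eigenbasis of $R$, the entries of $W_{IO}G_OW_{OI}-\tau\tr G_O$ have second moments at most $2\tau^2\|G_O\|_\hs^2$. Thus $\ee\|X\|\le C_zK^{0.06-1/3}$. When $\|X\|\le1/2$, adding the $OO$ block gives
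\[\big|\tr(M_T-z)^{-1}-\tr R-\tr G_O\big|\le2\|X\|\tr|R|+2\|R^{1/2}W_{IO}G_O\|_\hs^2.\]
The last term has mean $2\tau\tr|R|\,\|G_O\|_\hs^2$, so the right side tends to zero in probability. Also $\im\tr G_O\to0$. Therefore $\im\tr(M_T-z)^{-1}-\im\tr R\to0$ in probability for each $z$, and the two point processes have the same limit. In particular $u(x)=\kappa x/\pi$, and $\xi_n$ converges to $\sine$. Every subsequence has a further subsequence with this property, which completes the proof.
\end{proof}

\section{Proof of Sharpness}\label{sec:sharp}
To finish the proof of Theorem \ref{thm:main}, it suffices to exclude both limits along any subsequence with $g_n\to g\in(0,\infty)$. We assume this throughout the section and allow constants to depend on $g$. The Poisson limit is excluded by level repulsion.

\begin{theorem}
For small $\epsilon>0$, we have $\limsup_n\pp(\mu_n([-\epsilon,\epsilon])\ge2)\le C\epsilon^{5/2}$.
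\end{theorem}
A Poisson limit of $\xi_n$ would make this probability at least $\epsilon^2/C$, since $u$ is bi-Lipschitz.
\begin{proof}
Put $K=\epsilon^{-1/36}$, and center the frame at height $Y=3\max\{1,g^2\}$. Since $|m_0'(iy)|\le\im m_0(iy)/y$, \eqref{eq:ims} and \eqref{eq:center} show that $\max_{Y\le y\le K}|m_0(iy)|$ has $L^p$ norm at most $C_p\log K$ for large $n$. We discard events of probability $\oh(K^{-p})$, with $p$ arbitrarily large, and may thus assume that this maximum is at most $K^{0.1}$.

Diagonalize $A=M_0$ and split it into $I$ and $O$ at $\pm K$, as before. Then
\[|I|\le2K^{1.1},\qquad\im m^O(iK^{1/3})\le2K^{1/3-0.9},\qquad|m^O(iK^{1/3})|\le CK^{0.1}\log K.\]
By Lemma \ref{lem:char}, we may assume that the inverse $G_O$ of the $OO$ block of $M_T$ satisfies $\|G_O\|_\hs\le K^{-1/3}$. By Gaussian concentration, we may also assume $\|G_OW_{OI}\|\le\sqrt K$, where $W=W_T$.

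Suppose $M_T$ has two eigenvalues in $[-\epsilon,\epsilon]$, and let their normalized eigenvectors be the columns of $U$. A unit vector $\psi$ in their span satisfies $\psi_O=G_O((M_T\psi)_O-W_{OI}\psi_I)$ and $\|M_T\psi\|\le\epsilon$. Hence $\|\psi_I\|^2\ge1/(16K)$. By the Cauchy--Binet formula, two rows $i,j\in I$ of $U$ form a matrix whose squared determinant is at least $K^{-5}$. Its singular values are at most one, so both are at least $K^{-5/2}$.

The compression of $(M_T-i\epsilon)^{-1}$ to $\{i,j\}$ thus has imaginary part at least $K^{-5}/(2\epsilon)$, and its inverse has norm at most $2\epsilon K^5$. This inverse is the $\{i,j\}$ block of $W$ plus an independent matrix. The three Gaussian variables $W_{ii},W_{ij},W_{jj}$ must therefore lie in prescribed intervals of length $\oh(\epsilon K^5)$. Summing over pairs bounds the probability by $C|I|^2(\epsilon K^5)^3\le C\epsilon^3K^{18}=C\epsilon^{5/2}$.
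\end{proof}

The limit $\sine$ is excluded because the spectrum fluctuates too much on large scales.

\begin{theorem}
The processes $\xi_n$ do not converge to $\sine$.
\end{theorem}
\begin{proof}
Suppose they do. Translating $H_n$ by $x/(N\varphi)$ changes its law by $\oh(|x|/(\sqrt N\varphi))=o(1)$ in total variation. The limit of $\mu_n$ is therefore stationary, so it is a dilation of $\sine$. The form factor of $\sine$ is $\oh(|k|)$ at frequency $k$, see \cite{Mehta}. Hence $\sum_j(x_j-iy)^{-2}$ has variance at most $Cy^{-4}$ for this process. By \eqref{eq:ims}, which controls both the distant points and the higher moments, $\limsup_n\operatorname{Var}m_T'(iy)\le Cy^{-4}$. Integrate from $Y$ to $Y'$, use Theorem \ref{thm:fluct} at height $Y'$, and let $Y'\to\infty$. This gives
\beq{eq:upper}
\limsup_n\operatorname{Var}m_T(iY)\le CY^{-2}.
\eeq

We show that this fails for $Y=2^kY_0$, where $Y_0$ is a large constant and $k$ is large. Starting from $E_n+iY/(N\varphi)$, solve $\dot z=-\ee S_t(z)$ backwards through the levels $n,\dots,n-k$. In the units \eqref{eq:micro} of level $n-j$, with $b=0$, that level lasts for the time $2^{cj}g_n^2\le2g^2$. By \eqref{eq:ims}, the height $y$ of the path during this time lies in $[2^{k-j}Y_0,2^{k-j+1}Y_0]$.

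Along the path put $m=S_t(z)/\varphi$, $e=m-\ee m$ and $\mathcal V=\ee|e|^2$. By \eqref{eq:burgers},
\[\frac{d\mathcal V}{ds}=2\re\ee[|e|^2m']+\re\ee[\bar em'']+2\,\ee\tr|M_s-z|^{-4}.\]
All moments of $e$ and $\im m$ are bounded, uniformly in $k$ and $Y_0$ for large $n$. We have $|m'|\le\im m/y$ and $|m''|\le2\im m/y^2$. Splitting according to whether $\im m\le\sqrt y$, the first term is at least $-2y^{-1/2}\mathcal V-Cy^{-10}$. The second is at least $-C\sqrt{\mathcal V}y^{-2}\ge-y^{-1/2}\mathcal V-Cy^{-7/2}$. The third is at least $y^{-3}/C$, by the lower bound on the density of states. For $Y_0$ large, we obtain
\[\frac{d\mathcal V}{ds}\ge-3y^{-1/2}\mathcal V+y^{-3}/C.\]

At the end of level $n-k$, therefore, $\mathcal V\ge2^{ck}/C$, where $C$ now depends on $Y_0$. At the start of each later level $\mathcal V$ is halved, since $S_0$ is the average of two independent copies. During level $n-j$ it decreases by a factor no smaller than $\exp(-C2^{-(k-j)/2})$, and the product of these factors is bounded below. Thus
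\[Y^2\operatorname{Var}m_T(iY)\ge2^{(1+c)k}/C\]
for large $n$. Since $c>-1$, this contradicts \eqref{eq:upper} when $k$ is large.
\end{proof}

\section{Proof of the Eigenfunction Bounds}\label{sec:vectors}
We begin with delocalization, which follows from the characteristics already constructed.

\begin{proof}[Proof of Theorem \ref{thm:vectors}, second part]
Condition on the initial data as in Section \ref{sec:goe}, and take the characteristic in \eqref{eq:hit} with $s=T$ and $z=i\log^3T$. Let $y_s=\im z_s$ and $q_x=\im(M_s-z_s)^{-1}_{xx}$. By It\^o's formula, the drift of $q_x$ is at most $q_x/y_s^2$, and the rate of its quadratic variation is at most $2q_x^2/y_s^2$. With $Q_s=\sum_xq_x^2$, the process $Q_s\exp(-4\int_0^sy_{s'}^{-2}ds')$, stopped when $y_s=1$, is a nonnegative supermartingale.

On the event \eqref{eq:hit} the integral is bounded, and $Q_0\le\im m_0(w)/\im w\le C/T$. Hence $TQ_T$ is tight. Every eigenvector of $M_T$ with eigenvalue in $[-1,1]$ satisfies $\psi(x)^2\le Cq_x\log^3T$. With probability $1-o(1)$, all of them therefore satisfy $\sum_x\psi(x)^4\le T^{-1}(\log T)^{6.5}$.

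This holds along any sequence of energies within $1/\jb{E_n}$ of $E_n$, and so uniformly over such energies. Cover that window by intervals of length comparable to $1/(N\varphi)$. By the Cauchy--Schwarz inequality and \eqref{eq:wegner}, the expected number of exceptions in each interval is $o(1)$.
\end{proof}

For localization we remove layers until the system is small. The next lemma treats the small system.

\begin{lemma}\label{lem:site}
Suppose $E\to\infty$ and $\varphi^{-1}\le N\le\varphi^{-3/2}$, where $\varphi=\varphi(E)$. For each $\epsilon>0$, the expected number of eigenfunctions of $H_n$ with eigenvalue in $J=[E-2/E,E+2/E]$ and $\max_x\psi(x)^2\le1/(1+\epsilon)$ is $o(N\varphi/E)$.
\end{lemma}
\begin{proof}
Use the weights of Lemma \ref{lem:weights} at the left endpoint of $J$. By \eqref{eq:avg}, the expected number is at most
\[\sum_x\int_J\ee\big[w_x1\{\Sigma_x'(E')\ge\epsilon\}\big]\,dE'.\]
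By that lemma, it suffices to show that $1+\Sigma_x'(E')=(G^2)_{xx}(E')/G_{xx}(E')^2$ tends to one in probability, uniformly in $E'\in J$.

Put $d=1/(N\varphi E)$. With probability $1-\oh(1/E)$ there is no eigenvalue within $d$ of $E'$. Moreover, Theorem \ref{thm:dos} gives
\[\ee\int_{\lambda>E/2,\ |\lambda-E'|>d}\frac{\rho_x(d\lambda)}{(\lambda-E')^2}\le C\varphi/d+CE\varphi(E/2)=o(E^{-2}).\]
On $\lambda\le E/2$, the function $E/(E'-\lambda)$ is bounded and tends locally uniformly to one, and the measures $\ee\rho_x$ are tight. Hence $EG_{xx}(E')\to-1$ and $E^2(G^2)_{xx}(E')\to1$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vectors}, first part]
Write $g_r=2^{-cr/2}\varphi$ and $\zeta_r=(g_r+t_r)^{1/8}$. Suppose $r_*=r_*(n)\le n$ satisfies
\beq{eq:rstar}
\sum_{r_*<r\le n}\zeta_r^{1/4}\to0,\qquad\jb{E_n}\sum_{r_*<r\le n}\Big(rt_r+\frac1{2^r\varphi}\Big)\to0.
\eeq
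We claim that typical eigenfunctions near $E_n$ lie within $o(1)$ of distinct eigenfunctions of $\sum_{r\le r_*}\sqrt{t_r}\,\Phi_{n,r}$, with eigenvalues within $2/\jb{E_n}$ of $E_n$.

Consider one block at a level $r>r_*$ and an energy $E$ within $2/\jb{E_n}$ of $E_n$. Let $y=C_0/(2^r\varphi)$ with $C_0$ a large constant, and write $\zeta=\zeta_r$. Cover $[-1/2,1/2]$ by $\oh(1/\zeta)$ intervals of length $\zeta$. For each, choose a smooth $f$ that equals one on it, is supported in the concentric interval of length $2\zeta$, and has $\|f\|_{C^2}\le C\zeta^{-2}$. Lemma \ref{lem:step} gives $\ee\|F_{t_r}-F_0\|_\hs^2\le C\zeta^4$. By \eqref{eq:minami}, $F_0$ has rank at least two with probability at most $C\zeta^{3/2}$.

Outside an event of probability $C\zeta^{1/2}$, we thus have $\|F_{t_r}-F_0\|\le\zeta$ and $\operatorname{rank}F_0\le1$ for all these $f$. An eigenfunction $\psi$ of $H_r$ with eigenvalue within $y/2$ of $E$ then satisfies $\|\psi-F_0\psi\|\le\zeta$ for one of them. It lies within $2\zeta$ of a normalized eigenfunction of $H_r(0)$, and the eigenvalues differ by at most $Crt_r+2y$. By orthogonality, different $\psi$ have different partners. By the Cauchy--Schwarz inequality and \eqref{eq:wegner}, the expected number of exceptions in this interval is at most $C\zeta^{1/4}$. At each level, $\oh(N\varphi/\jb{E_n})$ pairs of blocks and intervals cover the window. Summing over levels with \eqref{eq:rstar} proves the claim.

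It remains to choose $r_*$. Passing to subsequences, we may assume that $E_n$ is bounded or tends to infinity. If it is bounded, then $c>0$ and every $r_*\to\infty$ satisfies \eqref{eq:rstar}. If $c=0$, take $r_*=n-k_n$ with $k_n\to\infty$ sufficiently slowly. In both cases the partners are supported in balls of radius $r_*$. If $c\ne0$ and $E_n\to\infty$, take
\[r_*=\min\big\{n,\lfloor\tfrac32\log_2(1/\varphi)\rfloor\big\}.\]
Then \eqref{eq:rstar} holds because $g_r$ is geometric in $r$ and $\max\{g_0,g_n\}\to0$. Lemma \ref{lem:site}, applied to each block at level $r_*$, shows that all but a vanishing fraction of the partners concentrate on a single site.
\end{proof}

\end{document}
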